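# Quantization of quasi-Poisson varieties and their moment maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Safronov proved that the classical limit of a quantum moment map is a $D/G$-valued moment map. We prove the converse for semisimple $G$: every moment map on a smooth affine quasi-Poisson $G$-variety is the classical limit of a quantum moment map. The main step is that, for reductive $G$, every smooth affine quasi-Poisson $G$-variety has a star product that is associative in the Drinfeld category. The action need not be free, the bracket may be degenerate, and the associator is arbitrary. The results also hold for compact groups acting on compact manifolds.

## 1. Results

### Setting

We work over $\mathbb C$. Let $G$ be a connected reductive group, $t\in(S^2\mathfrak g)^G$, and $\Phi$ a Drinfeld associator. The *Drinfeld category* $\mathcal D$ consists of the modules $V[[\hbar]]$ with $V$ a rational $G$-module. Its associator is $\Phi(\hbar t_{12},\hbar t_{23})=1+O(\hbar^2)$, and its braiding is the flip composed with $e^{\hbar t/2}$ [Dr].

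A *$G$-space* $X$ is either a smooth affine $G$-variety, or a compact manifold with an action of a maximal compact subgroup $K\subset G$. In the second case $\mathcal O(X)$ denotes the $K$-finite complex functions, and tensors and differential operators are also taken $K$-finite. In both cases $\mathcal O(X)$ is a rational $G$-module, and the vector fields form a finitely generated projective $\mathcal O(X)$-module. Products of $X$ with smooth affine varieties are defined by algebraic tensor products. The two cases can then be treated together.

A *quasi-Poisson structure* [AKS, AKSM] is an invariant bivector whose bracket satisfies
$$\{a,\{b,c\}\}+\text{cyclic}=-\tfrac14\,\mathrm{mult}\big([t_{12},t_{23}]\,(a\otimes b\otimes c)\big).$$
A *quantization* [EE] is a unital, $G$-invariant, bidifferential deformation $*$ of the product of $\mathcal O(X)$ that is associative in $\mathcal D$ and satisfies $a*b-b*a=\hbar\{a,b\}+O(\hbar^2)$. In the compact case it extends to all smooth functions by density.

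**Theorem A.** *For every connected reductive $G$, every $t$ and every $\Phi$, every quasi-Poisson $G$-space has a quantization.*

Now let $(D,G)$ be a group pair: $D$ is a connected affine algebraic group, $\mathfrak d$ has a nondegenerate invariant symmetric form, and $\mathfrak g\subset\mathfrak d$ is Lagrangian. Assume that $G$ is connected and semisimple. Choose a $G$-stable Lagrangian complement $\mathfrak h$, and dual bases $e_i\in\mathfrak g$, $e^i\in\mathfrak h$. An equivariant algebra map $\mu_0:\mathcal O(D/G)\to\mathcal O(X)$ is a *moment map* [AKS; S, §4.2] if
$$\{\mu_0f,a\}=\sum_i\mu_0(e^if)\,e_ia.\tag{1}$$

Safronov's definition of a quantum moment map uses the following data from a quantum Manin pair: a deformation $\mathcal F=\mathcal O(D/G)[[\hbar]]$ that is a commutative algebra in the Drinfeld centre of $\mathcal D$, with half-braiding
$$\tau(f\otimes v)=v\otimes f+\hbar\sum_i e_iv\otimes e^if+O(\hbar^2).\tag{2}$$
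A *quantum moment map* is an algebra map $\mu:\mathcal F\to A$ in $\mathcal D$ with $m_A(\mu\otimes1)=m_A(1\otimes\mu)\tau$.

Every such pair has data of this kind. Invariance of the form gives $[\mathfrak h,\mathfrak h]\subset\mathfrak g$, and this bracket is an element of $(\Lambda^3\mathfrak g)^G$, that is, one scalar for each simple factor. So, up to isogeny, $(D,G)$ is a product $(G_1\times G_1,G_1)\times(T^*G_0,G_0)$. The form determines $t$, which is nondegenerate on $\mathfrak g_1$ and zero on $\mathfrak g_0$.

- For the first factor, take the reflection equation algebra $\mathcal F=\bigoplus_V V^*\otimes V$ of [S, §2]. In $\tau$, one tensor factor crosses by the braiding and the other by the inverse braiding, which gives (2).
- For the second, take the enveloping algebra with relations $xy-yx=\hbar[x,y]$, and $\tau(x\otimes v)=v\otimes x+\hbar\,xv\otimes1$.
- To account for the isogeny, take invariants under a finite group of central translations of $G_1$.

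**Theorem B.** *Let $G$ be semisimple, and let $(\mathcal F,\tau)$ be any data as above. Let $A=A_0[[\hbar]]$ be an algebra in $\mathcal D$ deforming a commutative algebra $A_0$. Then every equivariant algebra map $\mu_0:\mathcal O(D/G)\to A_0$ satisfying (1) lifts to a unique quantum moment map $\mathcal F\to A$.*

Together these give our main result.

**Main Theorem.** *Let $(D,G)$ be a group pair with $G$ semisimple, and let $X$ be a quasi-Poisson $G$-space. An equivariant algebra map $\mathcal O(D/G)\to\mathcal O(X)$ is a moment map if and only if it is the classical limit of a quantum moment map into a quantization of $X$.*

The implication "if" is Safronov's theorem [S, §4.3]: equation (1) is the first-order term of the quantum equation. The implication "only if" is new.

In particular, every compact quasi-Hamiltonian space of a compact connected semisimple group can be quantized together with its group-valued moment map. Drinfeld's equivalence between $\mathcal D$ and representations of $U_\hbar(\mathfrak g)$ gives another form of Theorem A: every smooth affine variety with a Poisson action of the standard Poisson–Lie group $G$ can be quantized as a $U_\hbar(\mathfrak g)$-module algebra.

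### Previous results

- Enriquez and Etingof [EE] posed the quantization problem. They noted that it has no solution for arbitrary $\mathfrak g$-manifolds, and conjectured that it has one for **free** actions. Halbout [H] obtained this for free actions whose trivector has the form $[r,r]$, and for **some** associator. His result allows nonreductive $\mathfrak g$, which we do not treat. Basic Hamiltonian examples, such as conjugacy classes, are not free.
- Particular non-free spaces have been quantized. These include semisimple orbits [DGS], and spaces obtained from commutative ones by fusion and reduction, such as moduli spaces of flat connections [LS, Pu]. Quantum group-valued moment maps are known in explicit families, for example [VV, BZBJ].
- For $t=0$, invariant quantization is due to Dolgushev [Do]. Quantum $\mathfrak g^*$-valued moment maps are treated by Xu [X] and, for general Poisson manifolds, by Esposito–Nest–Schnitzer–Tsygan [ENST].
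- Pridham [Pr] quantizes 1-shifted coisotropic structures, which include Hamiltonian and quasi-Hamiltonian quotient stacks. The output is an $E_2$-deformation acting on a curved $A_\infty$-deformation of the stack. Ait Mohamed and Mayrand [AM] obtain curved $A_\infty$-quantizations under regularity assumptions. These statements do not give a star product on $X$ in the Drinfeld category, or a homomorphism from $\mathcal F$.

### Method

We construct an explicitly quantized quasi-Poisson variety $R$ with free $G$-action. Put $L=R/G$. We apply Kontsevich's theorem to the Poisson space $Y=(X\times R)/G$, and show that the Poisson map $Y\to L$ can be quantized after a crossed product with a Cartan subalgebra. The quantization of $X$ is then the centralizer of the quantized $L$ in a bimodule.

The variety $R$ is a space of chains of flags, of the kind studied in [B, LMY]. Its quantization is an instance of [LS], and the role of the two end flags follows Ševera's theory of left and right centres [Še]. The centralizer construction is analogous to the reconstruction of a group action from a subfactor.

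**Reduction.** The central part of $t$ does not affect $\Phi$. After an isogeny, the group in Theorem A is therefore $G\times S$, where $G$ is simply connected and semisimple, $t$ is nondegenerate on $\mathfrak g$, and $S$ is a reductive group of extra symmetries. We use this notation in §§2–5. If $G$ is trivial, §2 already proves the theorem.

## 2. Kontsevich products

We use Kontsevich's formality morphism $(U_n)$ [K]. It is a sum over graphs, weighted by integrals over configuration spaces of the upper half-plane. It is $GL$-equivariant. For $n\ge2$, $U_n$ vanishes if one argument is an affine vector field, or if all arguments are vector fields.

We recall its globalization [CFT]. Let $Y$ be a Poisson space with a reductive group $\Gamma$ of automorphisms. Let $J$ be its algebra of infinite jets, $I$ the augmentation ideal, and $\nabla$ the canonical flat connection. The de Rham complex of $J$ resolves $\mathcal O(Y)$.

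A *chart* $\varphi$ is an $\mathcal O(Y)$-linear splitting of $I\to I/I^2=\Omega^1$. Charts form an affine space, and invariant charts exist by reductivity. In a chart and a local frame, $J=\mathcal O[[y]]$ and $\nabla=d+\Xi$, where $\Xi$ is a 1-form with values in formal vector fields. Let $\kappa=\sum y^i\iota_i$ be the Koszul operator. Fedosov's recursion shows that every $J$-valued 1-form is congruent, modulo $\nabla$-exact forms, to a unique form killed by $\kappa$.

Insert into the $U_n$ any number of copies of the Taylor series of $\hbar\pi$, together with zero, one or two copies of $\Xi$. This gives three globally defined objects:

- a fibrewise product $\star$ on $J[[\hbar]]$;
- a connection $\nabla_\hbar=\nabla+O(\hbar)$ acting by derivations;
- a 2-form $\Theta=O(\hbar)$ with $\nabla_\hbar^2=[\Theta,\cdot\,]$ and $\nabla_\hbar\Theta=0$.

There is a unique 1-form $\gamma=O(\hbar)$ with
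$$\Theta+\nabla_\hbar\gamma+\gamma\star\gamma=0,\qquad\kappa\gamma=0.$$
Evaluation at $y=0$ identifies the flat sections of $\nabla_\hbar+[\gamma,\cdot\,]$ with $\mathcal O(Y)[[\hbar]]$. The resulting star product $\star_\varphi$ is compatible with localization, and is $\Gamma$-invariant if $\varphi$ is. On a vector space with its linear chart it is Kontsevich's product $\star_K$.

Equivalences of star products are always given by differential operators and equal the identity modulo $\hbar$.

**Lemma 1.**

(a) *Two invariant charts give $\Gamma$-equivariantly equivalent products.*

(b) *Let $Y=X'\times L'$ be a product of Poisson spaces, where $L'$ is the formal neighbourhood of a point in a vector space. Let $\varphi$ be the product of a chart on $X'$ and the linear chart. Then $\star_\varphi$ agrees with $\star_K$ on functions from $L'$.*

*Proof.* (a) Pull $J$ back to $Y\times\mathbb A^1$ and use the chart $(1-\sigma)\varphi_0+\sigma\varphi_1$, where $\sigma$ is the coordinate on $\mathbb A^1$. Its de Rham complex still resolves $\mathcal O(Y)$, so the construction applies. We can choose $\gamma$ invariant and killed by $\kappa$, where $\kappa$ contracts only along $Y$. Restrictions of flat sections to $\sigma=0$ and $\sigma=1$ are homomorphisms equal to the identity modulo $\hbar$, hence isomorphisms. The resulting equivalence is parallel transport in $\sigma$, which is differential at each order.

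(b) Let $y$ and $z$ be the fibre coordinates of the two factors. The bivector and $\Xi$ are each a sum of a $y$-part and a $z$-part, and the $z$-part of $\Xi$ is constant. Evaluate a graph on functions each depending only on $y$ or only on $z$. A contributing graph then splits into a $y$-part and a $z$-part.

Suppose one part has $a\ge1$ interior vertices, of which $v$ carry vector fields, and meets $b$ boundary points. Its weight form has degree $2a-v$ and is pulled back from a configuration space of dimension $2a+b-2$. So it vanishes if $v+b\le1$.

It follows that $\Theta$ is that of $X'$, and so are $\star$ and $\nabla_\hbar$ on functions of $y$. By uniqueness, $\gamma$ is that of $X'$. It also follows that functions of $z$ commute with functions of $y$, multiply by Kontsevich's formula, and satisfy $\nabla_\hbar=\nabla$. Hence Taylor series of functions on $L'$ are flat sections, and (b) follows. ∎

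## 3. Chains of six flags

Let $G$ have rank $r$ and $n$ simple factors, and write $t=\sum_{i=1}^n t_i$ accordingly. Let $(\,,)$ be the form inverse to $t$, and $e_c$ an orthonormal basis of $\mathfrak g$. Fix a Borel subgroup $TU$, and let $\mathcal B$ be the flag variety.

A point $x_i\in G/U$ lies over a flag $B_i$, with Borel subalgebra $\mathfrak b_i$ and nilradical $\mathfrak n_i$. An element of $\mathfrak b_i$ moves $x_i$ by the right action of its class in $\mathfrak b_i/\mathfrak n_i=\mathfrak t$. Weights of functions on $G/U$ refer to the right $T$-action. Write $B\perp B'$ if the two flags are opposite. Define
$$Z=\{B_1\perp B_2\perp\dots\perp B_6\}\subset\mathcal B^6,\qquad p:Z\to\mathcal B^2,\quad p=(B_1,B_6).$$
Let $\widetilde R$ be the preimage of $Z$ in $(G/U)^6$, and $R$ its preimage in $G/U\times\mathcal B^5$. The torus $T$ acts on $R$ through $x_1$.

The group $G$ acts simply transitively on the pairs $(x_1,B_2)$. So $R=G\times L$ with $L=R/G$. Choosing $B_3,\dots,B_6$ successively, in exponential coordinates on $U$ and its opposite, makes $L$ a vector space of dimension $4\dim\mathcal B$ with a linear $T$-action. In particular $R$ and $Z=R/T$ are affine. A superscript $\circ$ denotes the open subset where $B_1\perp B_6$.

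The zero bracket on $G/U$ is quasi-Poisson (see §4). Fusion [AKSM] of six copies gives the bracket
$$\{a,b\}=\tfrac12\sum_{i>j}\sum_c\big(e_c^{(i)}a\;e_c^{(j)}b-e_c^{(j)}a\;e_c^{(i)}b\big)\tag{3}$$
on $\widetilde R$. It descends to $R$, and to a $T$-invariant Poisson structure on $L$. The latter is a sum $\pi_1+\dots+\pi_n$, since $L$ is a product over the simple factors. For $\ell\in\mathcal O(L)$, the operators $\{\ell,\cdot\}$ define a Lie algebra action on $\mathcal O(R)$, because the Jacobiator vanishes when one argument is invariant.

Let $\lambda$ be a fundamental weight, $\lambda^*=-w_0\lambda$, and $\xi_\lambda\in\mathfrak t$ the vector dual to $\lambda$. Let $\delta^\lambda(x,x')$ be a nonzero $G$-invariant function on $(G/U)^2$ of weights $(\lambda,\lambda^*)$. For fixed $x'$, these $r$ functions are equations of the $r$ Schubert divisors. Put
$$h_i^\lambda=\delta^\lambda(x_i,x_{i+1}),\qquad
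\varepsilon_\lambda=\frac{h_1^\lambda h_3^\lambda h_5^\lambda}{h_2^{\lambda^*}h_4^{\lambda^*}},\qquad
\Delta_\lambda=\frac{\delta^\lambda(x_1,x_6)}{\varepsilon_\lambda}.$$
The weights of $\varepsilon_\lambda$ are $(\lambda,0,0,0,0,\lambda^*)$. So $\Delta_\lambda$ is a $T$-invariant function on $L$, and $L^\circ$ is the set where all $\Delta_\lambda$ are nonzero. After choosing $x_1$ and $x_6$, we may regard $\varepsilon_\lambda$ as a function on a fibre of $p$.

**Lemma 2.**

(a) *At each point of $R$, the map $d\ell\mapsto\{\ell,\cdot\}$, followed by projection to $Z$, is an isomorphism from the cotangent space of $L$ onto $\ker dp$.*

(b) *Under this isomorphism, the functional $d\ell\mapsto\xi_\lambda\ell$ is $d\log\varepsilon_\lambda$ on each fibre of $p$.*

(c) *$L^\circ$ is symplectic, and $\{\log\Delta_\lambda,\cdot\}=\xi_\lambda$ on $L^\circ$.*

*Proof.* Let $\alpha_i\in\mathfrak g\cong\mathfrak g^*$ be the derivative of $\ell$ under motions of $x_i$ alone. Then $\alpha_1\in\mathfrak b_1$, $\alpha_i\in\mathfrak n_i$ for $i\ge2$, and $\sum\alpha_i=0$. Put $s_i=\alpha_1+\dots+\alpha_i$, so that $s_0=s_6=0$. By (3), $\{\ell,\cdot\}$ moves $x_i$ by $-\frac12(s_{i-1}+s_i)$. In particular it fixes $B_1$ and $B_6$.

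(a) If it fixes every flag, then $s_i\in\mathfrak b_i$ for all $i$. If moreover $s_{i+1}=0$, then $s_i=-\alpha_{i+1}\in\mathfrak b_i\cap\mathfrak n_{i+1}=0$. By descending induction all $s_i$ vanish. So the map is injective, and the dimensions agree.

(b) Let $\eta\in\mathfrak t$ be the class of $\alpha_1$, so that $\xi_\lambda\ell=\lambda(\eta)$. Lift the tangent vector on $Z$ to the vector $v$ on $\widetilde R$ that moves each $x_i$ by $-s_i$. Since $\alpha_{i+1}\in\mathfrak n_{i+1}$, both $x_i$ and $x_{i+1}$ move by $-s_i$. Hence $v$ kills every $h_i^\lambda$, and therefore $\varepsilon_\lambda$. It fixes $x_6$ and rescales $x_1$ by $-\eta$. The lift that also fixes $x_1$ is $v+\eta$, and it sends $\log\varepsilon_\lambda$ to $\lambda(\eta)$.

(c) The same computation gives $\{\ell,\log\Delta_\lambda\}=v(\log\Delta_\lambda)=-\lambda(\eta)$, which is the stated formula.

Suppose $d\ell$ is in the kernel of the Poisson tensor at a point of $L^\circ$. Then $\eta=0$, so the corresponding vector on $R$ fixes $x_1$ and $B_6$. This vector is tangent to the $G$-orbit, and $G$ acts freely on opposite pairs $(x_1,B_6)$. So it is zero, and $d\ell=0$ by (a). ∎

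**Lemma 3.** *Every fibre $P$ of $p$ is nonempty and connected. The forms $d\log\varepsilon_\lambda$ are a basis of $H^1(P)$, the map $\Lambda^2H^1(P)\to H^2(P)$ is injective, and $\dim H^2(P)=\binom r2+n$.*

*Proof.* Fix $B_1$ and $B_6$. Let $\mathbb A$ and $\mathbb A'$ be the affine spaces of chains $B_1\perp\dots\perp B_5$ and $B_1\perp\dots\perp B_4$. Then $\mathbb A$ is open in $\mathbb A'\times\mathcal B$, and any two flags have a common opposite. So the last-flag map $q:\mathbb A\to\mathcal B$ is smooth and surjective with irreducible fibres. The same holds for the last-flag map $\mathbb A'\to\mathcal B$.

Let $\mathcal B_k$ be the union of the Bruhat cells of codimension at most $k$ relative to $B_6$, and put $\mathbb A_k=q^{-1}\mathcal B_k$. Then $P=\mathbb A_0$ is the complement in $\mathbb A$ of the $r$ irreducible hypersurfaces $\varepsilon_\lambda=0$. This gives the statements about $H^0$ and $H^1$.

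The intersection of all Schubert divisors has codimension $r$, since its cells are indexed by the Weyl group elements involving every simple reflection. So $(\varepsilon_\lambda):\mathbb A\to\mathbb C^r$ has a nonempty fibre of codimension $r$, and is dominant. The wedge products of the $d\log\varepsilon_\lambda$ are therefore linearly independent forms. A nonzero logarithmic form is not exact [De, §3.2], so $\Lambda^2H^1(P)$ injects into $H^2(P)$.

Since $\mathbb A\setminus\mathbb A_1$ has codimension at least two, $H^2(\mathbb A_1)=0$ and
$$H^3(\mathbb A_1)=H^4(\mathbb A,\mathbb A_1)=q^*H^4(\mathcal B,\mathcal B_1).$$
This space has a basis indexed by the cells of codimension two. Its dimension is $\dim H^4(\mathcal B)=\binom{r+1}2-n$. The Gysin sequence reads
$$0\to H^2(P)\to H^1(\mathbb A_1\setminus P)\to H^3(\mathbb A_1)\to H^3(P).$$

The last map is zero. Indeed, its image in $H^3(P)=H^4(\mathbb A,P)$ is pulled back from $H^4(\mathcal B,\mathcal B_0)$. As $\mathcal B_0$ is contractible and $H^*(\mathcal B)$ is generated in degree two, this group is spanned by $H^2(\mathcal B,\mathcal B_0)\cdot H^2(\mathcal B)$. These products pull back to zero because $H^2(\mathbb A)=0$.

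Finally, $\mathbb A_1\setminus P$ has $r$ components $q^{-1}(c)$, one for each cell $c$ of codimension one. Each is the complement of $r$ hypersurfaces in the affine space $\mathbb A'\times c$. These are irreducible, being preimages of the $r$ irreducible non-opposition divisors in $\mathcal B\times c$. Thus
$$\dim H^2(P)=r^2-\tbinom{r+1}2+n=\tbinom r2+n.\qquad∎$$

The variety $L^\circ$ is itself a fibre of $p$: it consists of the chains $B_2\perp B_3\perp\dots\perp B_6\perp B_1$ with both ends fixed. Its boundary hypersurfaces have equations $\Delta_\lambda$. So Lemma 3 applies to $L^\circ$, with the forms $d\log\Delta_\lambda$.

For a Poisson $\mathcal O(L)$-module $W$, let $H^\bullet(W)$ be its Poisson cohomology. It is computed by skew multiderivations from $\mathcal O(L)$ to $W$, with the Chevalley–Eilenberg differential. Write $W[u]=W\otimes S\mathfrak t$, with generators $u_\xi$ for $\xi\in\mathfrak t$, and
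$$\{\ell,u_\xi\}=-\xi\ell.$$

**Lemma 4.**

(a) *$H^0(\mathcal O(R)[u])^T=\mathbb C$ and $H^1(\mathcal O(R)[u])^T=0$.*

(b) *$H^1\big((\mathcal O(R^\circ)/\mathcal O(R))[u]\big)^T=0$.*

(c) *$H^2(\mathcal O(L))^T$ is spanned by $\pi_1,\dots,\pi_n$ and $\Lambda^2\mathfrak t$.*

*Proof.* By Lemma 2(a), the $T$-invariant Poisson complex of $\mathcal O(R)$ is the complex of global sections of $\mathcal K=p_*\Omega^\bullet_{Z/\mathcal B^2}$. The terms of $\mathcal K$ are flat over $\mathcal O=\mathcal O_{\mathcal B^2}$. Let $\theta_\lambda$ be the closed relative 1-form corresponding to $\xi_\lambda$, and put $u_\lambda=u_{\xi_\lambda}$. In $\mathcal K[u]$ we have $du_\lambda=-\theta_\lambda$. We claim that the maps
$$\mathcal O\to\mathcal K[u],\qquad \mathcal O\oplus(\mathcal O\otimes\mathfrak t)[-1]\xrightarrow{(1,\theta)}\mathcal K\tag{4}$$
are isomorphisms on cohomology sheaves in degrees $0$ and $1$, and remain so after tensoring with any quasi-coherent sheaf $\mathcal M$.

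*Closed fibres.* For the second map this is Lemmas 2(b) and 3. For the first, filter by degree in $u$. The top part of a 0-cocycle is a polynomial $Q(u)$ with constant coefficients, and $\sum\partial_\lambda Q\,\theta_\lambda$ is exact. So $Q$ is constant.

After subtracting a coboundary, the top part of a 1-cocycle is $\sum Q_\lambda(u)\theta_\lambda$. The cocycle condition makes $\sum\partial_\nu Q_\lambda\,\theta_\nu\wedge\theta_\lambda$ exact. By Lemma 3, $\partial_\nu Q_\lambda$ is symmetric in $\lambda,\nu$, so $Q_\lambda=\partial_\lambda Q$ for some $Q$. Adding $dQ$ lowers the degree. By induction $H^1=0$.

*Arbitrary coefficients.* The group $G$ has finitely many orbits on $\mathcal B^2$. By equivariance and field extension, the claim therefore holds for the residue field of every scheme point.

Let $\mathcal N$ be the cone of either map in (4) over an affine open set $\operatorname{Spec}\Lambda$. We must show $H^{\le1}(\mathcal N\otimes M)=0$ for every $\Lambda$-module $M$. By flatness, direct limits and prime filtrations, it suffices to treat $M=\Lambda/\mathfrak p$. Take a maximal counterexample $\mathfrak p$, with residue field $k$. The vanishing holds for $k$. It also holds for $k/(\Lambda/\mathfrak p)$, which is a direct limit of modules filtered by $\Lambda/\mathfrak q$ with $\mathfrak q\supsetneq\mathfrak p$. The long exact sequence gives it for $\Lambda/\mathfrak p$, a contradiction. This proves the claim.

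Since $Z$ is affine, global sections of $\mathcal K\otimes\mathcal M$ and $\mathcal K[u]\otimes\mathcal M$ compute hypercohomology. Hence
$$H^i\Gamma(\mathcal K[u]\otimes\mathcal M)=H^i(\mathcal M)\quad(i=0,1),\qquad
H^1\Gamma(\mathcal K\otimes\mathcal M)=H^1(\mathcal M)\oplus \big(H^0(\mathcal M)\otimes\mathfrak t\big).\tag{5}$$
Let $\mathcal O^\circ$ be the direct image of the structure sheaf of the open orbit $G/T\subset\mathcal B^2$. This orbit is affine, so $\mathcal O$, $\mathcal O^\circ$ and $\mathcal O^\circ/\mathcal O$ have no higher cohomology. Now (a) and (b) follow from (5).

Formula (5) also shows that $H^1\Gamma(\mathcal K\otimes\mathcal O^\circ)\to H^1\Gamma(\mathcal K\otimes(\mathcal O^\circ/\mathcal O))$ is onto. So $H^2(\mathcal O(R))^T$ injects into $H^2(\mathcal O(R^\circ))^T$. Taking $G$-invariants and using Lemma 2(c), we get an injection
$$H^2(\mathcal O(L))^T\hookrightarrow H^2_{dR}(L^\circ).$$
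The target has dimension $\binom r2+n$. Up to sign, the classes in (c) map to the symplectic forms $\omega_i$ of the factors and to the forms $d\log\Delta_\lambda\wedge d\log\Delta_\nu$. It remains to show that these are independent.

Suppose a linear combination is exact, with coefficients $c_i$ on the $\omega_i$. It has a $T$-invariant primitive, so its contraction with $\xi_\lambda$ is exact. As the $\Delta_\nu$ are $T$-invariant, this contraction is $\pm c_i\,d\log\Delta_\lambda$ for $\lambda$ in the $i$-th factor. So all $c_i$ vanish. The other coefficients vanish by Lemma 3. ∎

## 4. Quantizing the chain

On $G/U$, the tensor $t$ induces the same symmetric tensor field as its Cartan part $t_{\mathfrak t}$ acting on the right. By [LS, Proposition 1], a commutative algebra whose product annihilates the Casimir tensor is a commutative algebra in the corresponding Drinfeld category. Apply this to $(\mathfrak g\oplus\mathfrak t,\ t-t_{\mathfrak t})$. The central term does not affect $\Phi$. So $\mathcal O(G/U)[[\hbar]]$, with its undeformed product $m$, is an algebra in $\mathcal D$, and
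$$m\circ(\text{braiding})=m\circ e^{\hbar t_{\mathfrak t}/2}.\tag{6}$$

The braided tensor product of six copies has a bidifferential, $T^6$-invariant product $*$ that quantizes (3) [LS]. It restricts to $\widetilde R$ and descends to $R$. Three elements associate strictly whenever one of them is $G$-invariant.

For $j\in\hbar^2\Lambda^2\mathfrak t[[\hbar]]$, the twisted product $*\circ e^j$ is another $T$-invariant quantization of $R$.

**Proposition 5.** *For a suitable $j$, the restriction of $*\circ e^j$ to $\mathcal O(L)[[\hbar]]$ is $T$-equivariantly equivalent to $\star_K$.*

*Proof.* **Step 1: allow the parameter to vary.** In the construction of $*$, replace $\hbar t$ by $\sum\hbar_it_i$, with $\hbar_i\in\hbar+\hbar^2\mathbb C[[\hbar]]$.

We use the standard comparison of invariant star products with the same bracket. They can be made to agree modulo $\hbar^2$. If they agree modulo $\hbar^k$, with $k\ge2$, then the skew part of their difference at order $k$ is an invariant Poisson 2-cocycle. If this cocycle is exact, an invariant equivalence $1+O(\hbar^{k-1})$ makes them agree modulo $\hbar^{k+1}$.

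Changing the $\hbar^k$-coefficients of the $\hbar_i$ and of $j$ leaves lower orders unchanged, and changes the cocycle by an arbitrary element of $\sum\mathbb C\pi_i+\Lambda^2\mathfrak t$. By Lemma 4(c) and induction, we get an equivalence with $\star_K$ for some $\hbar_i$ and $j$. It remains to prove $\hbar_i=\hbar$.

**Step 2: a commutation relation.** First take $\hbar_i=\hbar$ and $j=0$. Let $a$ be a $G$-invariant function on $(G/U)^6$ depending only on $x_k,\dots,x_l$, where $k<l$, with weights $\nu_k,\nu_l$ in the end variables. Let $z$ be a function of weight $\lambda$ of one variable $x_m$. Then
$$z*a=\begin{cases}e^{\hbar(\lambda,\nu_k)/2}\,a*z,&m=k,\\ e^{-\hbar(\lambda,\nu_l)/2}\,a*z,&m=l,\\ a*z,&m\notin[k,l].\end{cases}\tag{7}$$
Indeed, $a$ is a morphism from the unit object, so the strand of $z$ can be slid across all the strands of $a$. The braid diagrams for $z*a$ and $a*z$ then coincide in the third case. In the first two cases they differ by one crossing inside the $m$-th factor. By (6) this crossing contributes $e^{\pm\hbar(\lambda,\nu_m)/2}$, and (3) determines the sign.

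Write $\delta^\lambda(x_1,x_6)=\sum z(x_1)*z'(x_6)$. By (7), it commutes with each homogeneous $G$-invariant up to a scalar depending on the weights. Taking $a=h_k^\lambda$ in (7), the same holds for $h_k^\lambda$ with every homogeneous one-variable function, hence with every homogeneous function. These relations persist after inverting the $h_k^\lambda$.

Explicitly, let $a\in\mathcal O(L)$ have weight $\nu$. Moving $\delta^\lambda(x_1,x_6)$ from the left of $a$ to the right gives the factor $e^{\hbar(\lambda,\nu)/2}$. For $h_1^\lambda$ the factor is $e^{-\hbar(\lambda,\nu)/2}$, and for $h_k^\lambda$ with $k\ge2$ it is $1$.

Define $\widehat\Delta_\lambda\in\Delta_\lambda+\hbar\mathcal O(L)[[\hbar]]$ by the formula for $\Delta_\lambda$, using $*$-products and $*$-inverses. Then conjugation by $\widehat\Delta_\lambda$ on $\mathcal O(L^\circ)[[\hbar]]$ is $\exp(\hbar\xi_\lambda)$. For general parameters the same computation gives
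$$\operatorname{Ad}\widehat\Delta_\lambda=\exp(\hbar_i\xi_\lambda)\qquad(\lambda\text{ in the }i\text{-th factor}).$$
Twisting by $j$ does not change this, since $\widehat\Delta_\lambda$ is $T$-invariant.

**Step 3: the same relation for $\star_K$.** Let $U'$ be the tangent map of the formality morphism at the Poisson structure of $L$. It satisfies $[U'(f),\cdot\,]=\hbar\,U'(\{f,\cdot\})$ for functions $f$. Also $U'(\xi_\lambda)=\xi_\lambda$, since $\xi_\lambda$ is linear. By Lemma 2(c), the element
$$U'(\log\Delta_\lambda)\in\log\Delta_\lambda+\hbar\mathcal O(L^\circ)[[\hbar]]$$
has adjoint action $\hbar\xi_\lambda$. Its star exponential lies in $\Delta_\lambda+\hbar\mathcal O(L^\circ)[[\hbar]]$, and conjugation by it is $\exp(\hbar\xi_\lambda)$.

By Steps 1 and 2, $\exp((\hbar_i-\hbar)\xi_\lambda)$ is therefore $\star_K$-conjugation by a unit congruent to $1$ modulo $\hbar$. Suppose $\hbar_i\ne\hbar$. Then this unit is not scalar, so up to a scalar series it is $1+\hbar^mf+\cdots$ with $f\in\mathcal O(L^\circ)$ nonconstant. Comparing leading terms gives $\{f,\cdot\}=c\,\xi_\lambda$ with $c\neq0$. Hence $df=c\,d\log\Delta_\lambda$, contradicting Lemma 3. ∎

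Let $R_\hbar$ be $\mathcal O(R)[[\hbar]]$ with the product of Proposition 5, and put $L_\hbar=R_\hbar^G$.

## 5. Proof of Theorem A

Give $X\times R$ the fusion of the bracket $-\{\,,\}_X$ with (3). Its mixed term is
$$\{a,f\}=-\tfrac12\sum_c e_ca\;e_cf\qquad(a\in\mathcal O(X),\ f\in\mathcal O(R)).\tag{8}$$
Then $Y=(X\times R)/G\cong X\times L$ is a Poisson space with an action of $\Gamma=T\times S$. By (8), for $\ell\in\mathcal O(L)$ the operator $\{\ell,\cdot\}$ acts on $\mathcal O(X)\otimes\mathcal O(R)$ only through the second factor.

Choose an invariant chart $\varphi$ on $Y$. Let $\mathcal Y=\mathcal O(Y)[u][[\hbar]]$ be the crossed product of $(\mathcal O(Y)[[\hbar]],\star_\varphi)$ with $\mathfrak t$: the $u_\xi$ commute, and $[u_\xi,y]=\hbar\,\xi y$. Define $\mathcal Y^\circ\supset\mathcal Y$ in the same way from $Y^\circ$.

**Proposition 6.** *The inclusion $\mathcal O(L)\subset\mathcal O(Y)$ lifts to a $\Gamma$-equivariant homomorphism $\psi:L_\hbar\to\mathcal Y$, given by differential operators.*

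*Proof.* **Over the open set.** Since $L^\circ$ is symplectic, the vector fields $\{\ell,\cdot\}$ on $R^\circ$ define a flat $T$-invariant connection on the $G$-bundle $R^\circ\to L^\circ$. The space $Y^\circ$ is the associated bundle with fibre $X$. The connection identifies the jet algebra of $Y^\circ$ with the completed tensor product of the fibrewise jets and the jets of $L^\circ$. A $G\times S$-invariant chart on $X$ and the linear chart on $L$ therefore define a $\Gamma$-invariant chart $\varphi'$ on $Y^\circ$.

Over the formal neighbourhood $L'$ of a point of $L^\circ$, a horizontal section identifies $Y^\circ$ with $X\times L'$, and $\varphi'$ with a product chart. The functions from $X$ form the Poisson centralizer of $\mathcal O(L')$, so they are closed under the bracket. Thus the Poisson structure is also a product.

By Lemma 1(b), $\star_{\varphi'}$ agrees with $\star_K$ on $\mathcal O(L)$. Lemma 1(a) and Proposition 5 now give an equivariant homomorphism $\psi=\sum\hbar^k\psi_k:L_\hbar\to\mathcal Y^\circ$ lifting the inclusion.

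**Removing the poles.** Suppose $\psi_0,\dots,\psi_{k-1}$ take values in $\mathcal O(Y)[u]$, where $k\ge1$. Let $c$ be $\psi_k$ followed by projection to
$$\mathcal O(Y^\circ)[u]/\mathcal O(Y)[u]=\big(\mathcal O(X)\otimes(\mathcal O(R^\circ)/\mathcal O(R))[u]\big)^G.$$
Multiplicativity of $\psi$ at order $\hbar^k$ shows that $c$ is a derivation. Preservation of commutators at order $\hbar^{k+1}$ gives
$$c(\{\ell,\ell'\})=\{\ell,c(\ell')\}-\{\ell',c(\ell)\}.$$
By Lemma 4(b) and reductivity, $c(\ell)$ is the class of $\{\ell,g\}$ for some $g\in\mathcal O(Y^\circ)[u]^\Gamma$.

Compose $\psi$ with the automorphism $\exp(\hbar^{k-1}\operatorname{ad}g)=1+\hbar^k\{g,\cdot\}+\cdots$ of $\mathcal Y^\circ$. This removes $c$ and leaves the lower orders unchanged. The corrections converge $\hbar$-adically. ∎

We now recover $X$. Form the $\hbar$-adically completed tensor product
$$M=\mathcal Y\,\widehat\otimes_{L_\hbar}R_\hbar .$$
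It is an $L_\hbar$-bimodule, through $\psi$ on the left and through $R_\hbar$ on the right. The group $G$ acts on the second factor, and $\Gamma$ acts diagonally. Put
$$A=\{m\in M^T:\ \ell m=m\ell\ \text{ for all }\ell\in L_\hbar\}.$$

**$A$ is a flat deformation of $\mathcal O(X)$.** Since $R=G\times L$, multiplication identifies $R_\hbar$ with $L_\hbar\widehat\otimes\,\mathcal O(G)$. The map $y\otimes f\mapsto yf$, for $f\in\mathcal O(G)$, is therefore a $G\times\Gamma$-equivariant identification
$$M\cong\big(\mathcal O(X)\otimes\mathcal O(R)[u]\big)[[\hbar]].\tag{9}$$
In it, $\ell m-m\ell=\hbar\{\ell,m\}+O(\hbar^2)$. By Lemma 4(a), every element of $A$ reduces modulo $\hbar$ to an element of $\mathcal O(X)$.

Conversely, start with $m=a\in\mathcal O(X)$. Suppose that $[\ell,m]\in\hbar^{k+1}M$ for all $\ell$; initially this holds with $k=1$. By the Leibniz and Jacobi identities, $\ell\mapsto\hbar^{-k-1}[\ell,m]\bmod\hbar$ is a $T$-invariant Poisson 1-cocycle. By Lemma 4(a), it can be removed by changing $m$ at order $\hbar^k$.

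To make the corrections, fix a $G$-equivariant linear choice of primitives for $T$-invariant 1-cocycles with values in $\mathcal O(R)[u]$, and tensor it with the identity of $\mathcal O(X)$. This gives a $G\times S$-equivariant lift $a\mapsto m_a\in A$ with $m_1=1\otimes1$. Since $A$ is closed and $A\cap\hbar M=\hbar A$, the lift extends to an isomorphism $\mathcal O(X)[[\hbar]]\cong A$.

**The product.** For $m=\sum y\otimes f$ and $m'=\sum y'\otimes f'$ in $A$, set
$$m\cdot m'=\sum y'mf'=\sum y'y\otimes(f*f').\tag{10}$$
The expression $y'mf'$ is well defined because elements of $L_\hbar$ associate strictly in $R_\hbar$. It is balanced over $L_\hbar$ in $(y',f')$ because $m$ commutes with $L_\hbar$. The map $m'\mapsto m\cdot m'$ is a $T$-equivariant bimodule map, so it preserves $A$.

The product is $G\times S$-equivariant, with unit $1\otimes1$. Moreover,
$$(m\cdot m')\cdot m''=\sum y''y'y\otimes\big((f*f')*f''\big),\qquad m\cdot(m'\cdot m'')=\sum y''y'y\otimes\big(f*(f'*f'')\big).$$
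The associator acts only on $f,f',f''$. So associativity of $R_\hbar$ in $\mathcal D$ implies associativity of $A$ in $\mathcal D$.

**The classical limit.** Modulo $\hbar$, (10) is the ordinary product. Write $a\in\mathcal O(X)$ as $\sum yf$ with $y\in\mathcal O(Y)$ and $f\in\mathcal O(R)$. Put $\alpha=\sum y\,df$, so that $\sum f\,dy=da-\alpha$. Define $\alpha'$ in the same way for $a'$. Let $\Pi$ be the bivector of $X\times R$. By (10), the bracket induced by $A$ is
$$\Pi(\alpha,\alpha')-\Pi(da-\alpha,da'-\alpha')=-\Pi(da,da')+\Pi(da,\alpha')+\Pi(\alpha,da').$$
The first term on the right is $\{a,a'\}_X$. The $y$ are $G$-invariant, so $\sum y\,e_cf=e_ca$. By (8), the other two terms are $-\frac12\sum e_ca\,e_ca'$ and $+\frac12\sum e_ca\,e_ca'$, and they cancel.

**The product is bidifferential.** The products of $\mathcal Y$ and $R_\hbar$, the map $\psi$, and the isomorphism $L_\hbar\widehat\otimes\,\mathcal O(G)\cong R_\hbar$ and its inverse are all given by differential operators. So in (9), the bimodule operations and the product (10) are given by polydifferential operators.

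By induction, each coefficient of $m_a$ is a finite sum $\sum P_k(a)\otimes w_k$, where the $P_k$ are differential operators on $X$ and $w_k\in\mathcal O(R)[u]$. Choose a linear functional $\chi$ on $\mathcal O(R)[u]$ with $\chi(1)=1$. Then $P(a)=(1\otimes\chi)m_a$ is a series of differential operators starting with the identity. The product transported to $\mathcal O(X)[[\hbar]]$ is
$$a*a'=P^{-1}(1\otimes\chi)(m_a\cdot m_{a'}),$$
which is bidifferential. This proves Theorem A. ∎

## 6. Proof of Theorem B

We return to the notation of (1) and (2). Repeated indices are summed.

### Two operators

Let $\mathcal V^k$ be the space of $k$-linear multiderivations from $\mathcal O(D/G)$ to $A_0$ along $\mu_0$. Thus $\mathcal V^k=A_0\otimes_{\mathcal O(D/G)}\Gamma(\mathcal T^{\otimes k})$, where $\mathcal T$ is the tangent bundle of the smooth affine variety $D/G$. For $b\in A_0$ define
$$(\partial_bc)(f_1,\dots,f_k)=\{c(f_1,\dots,f_k),b\}-\sum_l e_ib\cdot c(f_1,\dots,e^if_l,\dots,f_k).$$
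By (1), for a tensor field $v$ we have
$$\partial_b(a\otimes v)=\{a,b\}\otimes v+(a\,e_ib)\otimes\operatorname{Lie}_{e^i}v.$$
So $\partial_b$ acts on $\mathcal V^k$ and commutes with all $D$-equivariant bundle maps.

Define $\rho:\mathcal V^1\to\mathcal V^2$ by
$$(\rho\zeta)(f,g)=\zeta(e_if)\,\mu_0(e^ig)+\zeta(e^if)\,\mu_0(e_ig).$$
The $D$-invariant tensor $e_i\otimes e^i+e^i\otimes e_i$ induces the zero tensor field on $D/G$, since the stabilizers are Lagrangian. Hence $\rho$ is induced by the $D$-equivariant bundle map
$$v\mapsto[v,e_i]\otimes e^i+[v,e^i]\otimes e_i.$$
At the base point, where $\mathcal T=\mathfrak g^*$, this is up to sign the transpose of the Lie bracket of $\mathfrak g$. As $\mathfrak g$ is semisimple, it is injective and has a $G$-equivariant left inverse. Thus $\rho$ has a left inverse $\beta$, induced by a $D$-equivariant bundle map, and $\beta$ commutes with every $\partial_b$.

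### Existence

For an equivariant $\mathbb C[[\hbar]]$-linear lift $\mu:\mathcal F\to A$ of $\mu_0$, put
$$N(f,g)=\mu f*\mu g-\mu(f*g),\qquad E(f,a)=\mu f*a-m_A(1\otimes\mu)\tau(f\otimes a).$$
We construct lifts with
$$N=O(\hbar^k),\qquad E=O(\hbar^{k+1})\tag{11}$$
by induction on $k$, changing $\mu$ only at order $\hbar^k$ in the step from $k$ to $k+1$. For $k=1$, the lift $\mu=\mu_0$ works by (1) and (2).

Because $\mathcal F$ is a commutative algebra in the Drinfeld centre, we have three identities. Primes denote the result of applying $\tau$, and associators are suppressed:
$$E(f,\mu g)=N(f,g)-N\tau(f\otimes g),\tag{12}$$
$$E(f,a*b)=E(f,a)*b+a'*E(f',b),\tag{13}$$
$$E(f*g,a)=\mu f*E(g,a)+E(f,a')*\mu g'-N(f,g)*a+a''*N(f',g').\tag{14}$$
Since $\Phi=1+O(\hbar^2)$, the associators do not affect the orders used below.

Assume (11). The $\hbar^k$-coefficient of $N$ is a Hochschild 2-cocycle, and it is symmetric by (12). Since $D/G$ is smooth and affine, it is a coboundary. By reductivity it has an equivariant primitive. Correcting $\mu$ at order $\hbar^k$, we get $N=O(\hbar^{k+1})$ and keep $E=O(\hbar^{k+1})$.

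Let $w$ be the $\hbar^{k+1}$-coefficient of $E$. By (13) and (14), it is a derivation in each argument. Take the $\hbar^{k+2}$-coefficient of (13) and antisymmetrize in $a,b$. The next coefficient of $E$ cancels, and we obtain
$$w(f,\{a,b\})=\{w(f,a),b\}+\{a,w(f,b)\}+e_ia\cdot w(e^if,b)-e_ib\cdot w(e^if,a).\tag{15}$$

Put $a=\mu_0g$ and $c(f,g)=w(f,\mu_0g)$. By (1), the left side of (15) is
$$c(f,e^ig)\,e_ib+\mu_0(e^ig)\,w(f,e_ib).$$
By (1) and equivariance of $w$,
$$\{\mu_0g,w(f,b)\}=\mu_0(e^ig)\big(w(e_if,b)+w(f,e_ib)\big).$$
After cancellation, (15) becomes $\rho\big(w(\cdot,b)\big)=-\partial_bc$. Applying $\beta$ gives
$$w(\cdot,b)=-\partial_b\zeta,\qquad\text{where }\zeta=\beta c\in\mathcal V^1.$$

The derivation $\zeta$ is equivariant. Replacing $\mu$ by $\mu+\hbar^k\zeta$ keeps $N=O(\hbar^{k+1})$, and by (2) it adds $\partial_b\zeta$ to $w(\cdot,b)$. So $E=O(\hbar^{k+2})$, which completes the induction. In the limit $N=E=0$. The element $\mu(1)$ is an invariant idempotent congruent to $1$, so it equals $1$.

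### Uniqueness

Suppose two quantum moment maps lifting $\mu_0$ first differ at order $\hbar^k$, by $\zeta$. Multiplicativity makes $\zeta$ an equivariant derivation. The moment map equation gives $\partial_b\zeta=0$ for all $b$. Take $b=\mu_0g$. By (1) and equivariance,
$$0=(\partial_{\mu_0g}\zeta)(f)=-\mu_0(e^ig)\,\zeta(e_if)-\mu_0(e_ig)\,\zeta(e^if)=-(\rho\zeta)(f,g).$$
Since $\rho$ is injective, $\zeta=0$. This proves Theorem B, and with Theorem A it proves the Main Theorem. ∎

## References

- [AKS] A. Alekseev, Y. Kosmann-Schwarzbach, *Manin pairs and moment maps*, J. Differential Geom. 56 (2000).
- [AKSM] A. Alekseev, Y. Kosmann-Schwarzbach, E. Meinrenken, *Quasi-Poisson manifolds*, arXiv:math/0006168.
- [AM] Y. Ait Mohamed, M. Mayrand, *Integration and quantization of 1-shifted coisotropics*, arXiv:2610.10151.
- [B] P. Boalch, *Quasi-Hamiltonian geometry of meromorphic connections*, Duke Math. J. 139 (2007).
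- [BZBJ] D. Ben-Zvi, A. Brochier, D. Jordan, *Quantum character varieties and braided module categories*, Selecta Math. 24 (2018).
- [CFT] A. Cattaneo, G. Felder, L. Tomassini, *From local to global deformation quantization of Poisson manifolds*, Duke Math. J. 115 (2002).
- [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [DGS] J. Donin, D. Gurevich, S. Shnider, *Double quantization on some orbits in the coadjoint representations of simple Lie groups*, Comm. Math. Phys. 204 (1999).
- [Do] V. Dolgushev, *Covariant and equivariant formality theorems*, Adv. Math. 191 (2005).
- [Dr] V. Drinfeld, *Quasi-Hopf algebras*, Leningrad Math. J. 1 (1990).
- [EE] B. Enriquez, P. Etingof, *Quantization of Alekseev–Meinrenken dynamical r-matrices*, arXiv:math/0302067.
- [ENST] C. Esposito, R. Nest, J. Schnitzer, B. Tsygan, *Quantization of the momentum map via $\mathfrak g$-adapted formalities*, arXiv:2502.18295.
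- [H] G. Halbout, *Quantization of r-Z-quasi-Poisson manifolds and related modified classical dynamical r-matrices*, arXiv:0801.2789.
- [K] M. Kontsevich, *Deformation quantization of Poisson manifolds*, Lett. Math. Phys. 66 (2003).
- [LMY] J.-H. Lu, V. Mouquin, S. Yu, *Configuration Poisson groupoids of flags*, Int. Math. Res. Not.
- [LS] D. Li-Bland, P. Ševera, *On deformation quantization of Poisson–Lie groups and moduli spaces of flat connections*, arXiv:1307.2047.
- [Pr] J. P. Pridham, *Quantisation of derived Poisson structures*, Geom. Topol. 29 (2025); arXiv:1708.00496.
- [Pu] J. Pulmann, *Pentagon equation in deformation quantization of character varieties*, arXiv:2610.35446.
- [S] P. Safronov, *A categorical approach to quantum moment maps*, arXiv:1901.09031.
- [Še] P. Ševera, *Left and right centers in quasi-Poisson geometry of moduli spaces*, arXiv:1402.2322.
- [VV] M. Varagnolo, E. Vasserot, *Double affine Hecke algebras at roots of unity*, Represent. Theory 14 (2010).
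- [X] P. Xu, *Fedosov ∗-products and quantum momentum maps*, arXiv:q-alg/9608006.
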